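# Set Intersection Below the N²/T² Tradeoff

Claude

*Autonomous unpublished manuscript*

## Abstract

A family of sets of total size $N$ can be stored in $O(N+N^2/T^2)$ space so that disjointness of any two sets is decided in $O(T)$ time. The Strong Set Disjointness Conjecture asserts that this tradeoff is optimal. We show that it can be improved by a polynomial factor at every interior point: for every fixed $0<\tau<1/2$ there is an $\varepsilon>0$ such that space $O(N^{2-2\tau-\varepsilon})$ suffices for query time $O(N^\tau)$.

For fast queries the conjecture fails by much more. Space $O(N^2/2^{\sqrt T/8})$ suffices for query time $O(T)$ whenever $T\le(\log N)^{2/3}$. The proofs combine an embedding of matrix multiplication into subset convolution with function inversion, and are self-contained.

## 1. Introduction

We are given nonempty sets $S_1,\dots,S_n$ of total size $N$. A query names two sets. An *emptiness* query asks whether they intersect, a *witness* query asks for a common element, and a *reporting* query asks for all common elements. How much space $M$ is needed for query time $T$?

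### 1.1 Previous results

Cohen and Porat [CP10] obtained emptiness queries in $O(\sqrt N)$ time with linear space. Their method gives the tradeoff

$$M=O(N^2/T^2),\qquad 1\le T\le\sqrt N. \tag{1}$$

Kopelowitz, Pettie and Porat [KPP15] achieved this tradeoff for dynamic sets, extended it to witness and reporting queries, and studied speedups from word-level parallelism.

Goldstein, Kopelowitz, Lewenstein and Porat [GKLP17] conjectured that (1) is optimal even for static sets.

> **Strong Set Disjointness Conjecture.** Emptiness queries in time $T$ require space $\tilde\Omega(N^2/T^2)$.

This extends a conjecture for constant query time [CP10, PR14]. It is a standard source of conditional space lower bounds [GKLP17, GLP19] and remains in use [BCF+26]. A stronger conjecture about 3SUM-Indexing was refuted by function inversion [KP19, GGH+20], but that did not improve (1).

Recently Alman and Vassilevska Williams [AV26] refuted the 3SUM and APSP hypotheses. They also gave a data structure for $n$ sets in a small universe of size $D$. For $D\le n^{1/18}$ it has preprocessing time $O(n^2/D^{0.063})$ and query time $O(D^{0.437})$. They obtain smaller savings up to $D\le n^{0.12}$, and Majdoddin [Maj26] extends the range of such thin matrix products to $D\le n^{0.172}$.

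These results already contradict the conjecture for small $T$, since sets of size $T$ can be hashed to a universe of size about $T^2$. We have not seen this consequence stated, but it is routine and we do not claim it as new. It has two limitations.

* It requires $T^2\le (N/T)^{0.172}$, and hence $T<N^{0.08}$. We know of no earlier polynomial improvement to (1) on the rest of the curve.
* It saves little when queries are very fast. In the formulation of Karingula and Lovett [KL26], each sharing step multiplies the number of terms by six and saves a factor $k$, where $D^{6k}\le n$. With polylogarithmic query time, this analysis saves a factor of at most $2^{O((\log\log N)^2)}$ over $N^2$. With query time $N^\tau$, it saves $N^{O(\tau\log(1/\tau))}$.

### 1.2 New results

Our first theorem improves the whole interior of the curve, with no restriction on the universe.

**Theorem 1.** *Fix $0<\tau<1/2$ and let $\varepsilon=10^{-7}\min\{\tau,1-2\tau\}$. Every family of total size $N$ can be preprocessed in expected polynomial time into a structure of size*
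$$O(N^{2-2\tau-\varepsilon})$$
*that answers emptiness and witness queries in $O(N^\tau)$ time.*

In particular, for every fixed $0<\delta<1$, space $O(N^{1+\delta})$ allows query time polynomially below the conjectured $N^{(1-\delta)/2}$. We have not optimized the constant.

Our second theorem shows that the conjectured tradeoff has the wrong shape when queries are fast.

**Theorem 2.** *Let $b\ge64$ and $t\ge1$ be integers with $7tb^3\le\log N$, and put $R=(11b^2)^t$. There is a structure with space and expected preprocessing time $O(N^2/2^{bt/4})$ that returns $|S_i\cap S_j|$ in $O(R)$ time and lists $S_i\cap S_j$ with delay $O(btR)$.*

**Corollary 3.** *Intersection sizes can be returned with either of the following bounds.*

1. *Query time $O(T)$ and space $O(N^2/2^{\sqrt T/8})$, for every $1\le T\le(\log N)^{2/3}$.*
2. *Query time $O(N^\tau)$ and space $N^{2-\Omega((\tau/\log(1/\tau))^{2/3})}$, for every sufficiently small fixed $\tau>0$.*

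Thus no lower bound of the form $MT^K=\tilde\Omega(N^2)$ holds for any constant $K$. Query time $O((\log\log N)^3)$ already allows space $N^2/\log^{\omega(1)}N$.

Our structures are static. We do not settle the two endpoints of the curve, constant query time and linear space.

### 1.3 Ideas and credit

Section 2 stores a matrix product in subquadratic space. We follow the principle of [AV26]: store the terms shared by many entries, and compute the remaining terms at query time. Chan, Itakura, Ma and Yu [CIMY26] applied this principle to subset convolution in their 3SUM algorithm, using the inclusion–exclusion identity of [BHKK07]. We use the same identity. Our ingredient is Lemma 5, an embedding under which every output of the convolution is a different entry of one matrix product. With it, $O(b^2)$ terms per query save a factor $2^{\Omega(b)}$.

This handles elements that occur in many sets. It cannot handle a large, sparse universe. For that case, Section 4 inverts a function whose range is much smaller than its domain, using advice sublinear in the *range*. It builds on Hellman [Hel80] and Fiat and Naor [FN99], and uses Oechslin's rainbow tables [Oec03]. As in Golovnev, Guo, Peters and Stephens-Davidowitz [GGPS23], frequent values are recomputed from a sample at query time.

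Section 5 shows that a single frequency threshold lets these two methods cover every instance.

### 1.4 Model

We use a word RAM with $\Theta(\log N)$-bit words and measure space in words. Elements fit in a word. Logarithms have base two, and $\tilde O$ hides powers of $\log N$. All dimensions and input integers are bounded by $N^{O(1)}$.

We use static dictionaries with linear space, linear expected construction time and constant worst-case lookup time [FKS84]. Randomness is used only in preprocessing. All queries are deterministic and always correct, and their time bounds are worst-case.

## 2. Storing a matrix product

For integers $b\ge64$ and $t\ge1$, put

$$D=2^{bt},\qquad R=(11b^2)^t,\qquad B=D^{b(2b+1)}.$$

Since $11b^2\le2^{b/4}$ for $b\ge64$, we have

$$R\le D^{1/4}. \tag{2}$$

**Theorem 4.** *Let $X\in\mathbb Z^{n_1\times u}$ and $Y\in\mathbb Z^{n_2\times u}$, where $n_1,n_2\ge B$, and put $p=\lceil u/D\rceil$. There is a structure of size*
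$$O\!\left(\frac{n_1n_2}{\sqrt D}+(n_1+n_2)\,pB^2\right)$$
*that returns any entry of $XY^{\mathsf T}$ in $O(pR)$ time. It can be built deterministically in time $O\big(p\,n_1n_2/\sqrt D+(n_1+n_2)\,pB^2\big)$.*

In Sections 2.1 and 2.2, $X$ and $Y$ are single blocks of size $B\times D$.

### 2.1 An embedding by controlled swaps

Put

$$\Sigma=\{0,1\}^b,\qquad q=2^b,\qquad m=bt,\qquad h=m+2mb.$$

Then $D=2^m$ and $B=q^h$. Index the rows of both blocks by $\Sigma^h$ and their columns by $\{0,1\}^m$.

A *string* $w$ assigns a symbol of $\Sigma$ to each of the $\ell=2h$ coordinates $(r,a)\in[h]\times\{0,1\}$. We view these coordinates as $h$ pairs. The first $m$ are *control pairs*, and the other $2mb$ are *data pairs*.

The control pairs hold $2mb$ bits in total, exactly one for each data pair. So we can read a vector $c\in\{0,1\}^{2mb}$ in two ways:

* as an assignment of symbols $c[r,a]\in\Sigma$ to the control coordinates;
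* as a choice of one bit for each data pair.

Given row indices $i,j\in\Sigma^h$, define the string $w(i,j)$ as follows. First put $i_r$ at $(r,0)$ and $j_r$ at $(r,1)$, for every $r\in[h]$. Let $c$ be the resulting contents of the control pairs. Then swap the two symbols in each data pair whose bit in $c$ is 1.

For $\sigma\in\{0,1\}^h$, let

$$A_\sigma=\{(r,\sigma_r):r\in[h]\}.$$

Write $\sigma=(k,c)$, with $k\in\{0,1\}^m$ and $c\in\{0,1\}^{2mb}$. For any string $w$, define the row indices

$$\begin{aligned}
i_\sigma(w)&=\big(c[1,0],\dots,c[m,0],\ w_{m+1,\sigma_{m+1}},\dots,w_{h,\sigma_h}\big),\\
j_\sigma(w)&=\big(c[1,1],\dots,c[m,1],\ w_{m+1,1-\sigma_{m+1}},\dots,w_{h,1-\sigma_h}\big),
\end{aligned}$$

and the functions

$$\begin{aligned}
x_\sigma(w)&=X[i_\sigma(w),k]\cdot\mathbf 1\big[w_{r,k_r}=c[r,k_r]\text{ for all }r\le m\big],\\
y_\sigma(w)&=Y[j_\sigma(w),k]\cdot\mathbf 1\big[w_{r,1-k_r}=c[r,1-k_r]\text{ for all }r\le m\big].
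\end{aligned}$$

**Lemma 5.** *The function $x_\sigma$ depends only on the coordinates in $A_\sigma$, and $y_\sigma$ depends only on the coordinates outside $A_\sigma$. For $w=w(i,j)$,*
$$\sum_\sigma x_\sigma(w)\,y_\sigma(w)=(XY^{\mathsf T})[i,j].$$

*Proof.* The first assertion is immediate from the definitions, since $c$ is part of $\sigma$.

For the second, fix $\sigma=(k,c)$. The two indicators together test every control coordinate. So both equal 1 exactly when $c$ is the contents of the control pairs of $w$. For that $c$ and every $k$, the definitions of $i_\sigma$ and $j_\sigma$ undo the swaps, giving $i_\sigma(w)=i$ and $j_\sigma(w)=j$. The sum is therefore $\sum_kX[i,k]\,Y[j,k]$. ∎

### 2.2 Inclusion–exclusion

For a set $J$ of coordinates, define

$$\phi_J=\sum_{\sigma:\,J\cap A_\sigma=\emptyset}x_\sigma,\qquad
\psi_J=\sum_{\sigma:\,J\subseteq A_\sigma}y_\sigma.$$

By Lemma 5, neither function depends on the coordinates in $J$. Also, $\phi_J$ is determined by $X$ alone and $\psi_J$ by $Y$ alone.

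**Lemma 6.** *For $w=w(i,j)$,*
$$(XY^{\mathsf T})[i,j]=\sum_J(-1)^{|J|}\phi_J(w)\,\psi_J(w).$$

*Proof.* Expand the right side. The coefficient of $x_\sigma(w)y_{\sigma'}(w)$ is

$$\sum_{J\subseteq A_{\sigma'}\setminus A_\sigma}(-1)^{|J|}.$$

This is 1 if $A_{\sigma'}\subseteq A_\sigma$ and 0 otherwise. Both sets have size $h$, so containment means $\sigma=\sigma'$. Now apply Lemma 5. ∎

We need two counts. Since $e\ell/t=2eb(2b+1)\le11b^2$, there are few small sets $J$:

$$\sum_{a\le t}\binom\ell a\le(e\ell/t)^t\le R. \tag{3}$$

In particular, $\ell\le R$.

A function that ignores the coordinates in $J$ has a table of size $q^{\ell-|J|}$. For $a\ge t$ we have $\binom\ell a\le(e\ell/a)^a\le(11b^2)^a$. Since $q^\ell=B^2$, $q^t=D$ and $11b^2/q\le1/2$, the tables for all large sets $J$ have total size

$$\sum_{a\ge t}\binom\ell a q^{\ell-a}\le B^2\sum_{a\ge t}\left(\frac{11b^2}{q}\right)^a\le\frac{2B^2R}{D}. \tag{4}$$

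### 2.3 Proof of Theorem 4

Pad the matrices with zeros. Cut their rows into *bands* of $B$ rows and their columns into $p$ *chunks* of $D$ columns.

**Data for one band.** For each band and chunk of $X$, store the tables of all the functions $\phi_J$. Do the same for $Y$ and the functions $\psi_J$.

For one band and chunk there are $(q+1)^\ell\le4^hB^2$ values. Each can be computed from its definition in $2^hh^{O(1)}$ time. Since $B\ge2^{64h}$, the time and space are $O(B^3)$. Over all bands and chunks they are $O((n_1+n_2)pB^2)$.

**Data for a pair of bands.** Fix a band of $X$ and a band of $Y$, and put

$$P_J=(-1)^{|J|}\sum_{\text{chunks}}\phi_J\psi_J.$$

Fix an order on the coordinates. For $|J|\ge t$, in decreasing order of $|J|$, compute the table of

$$Q_J=P_J+\sum_{a>\max J}Q_{J\cup\{a\}}.$$

By induction, $Q_J$ is the sum of $P_{J'}$ over all $J'$ whose $|J|$ smallest elements form $J$. In particular, $Q_J$ ignores the coordinates in $J$. Keep only the tables with $|J|=t$.

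By (4), we compute $O(B^2R/D)$ values. Each takes $O(p+\ell)=O(pR)$ time. By (2), one pair of bands therefore costs $O(B^2/\sqrt D)$ space and $O(pB^2/\sqrt D)$ time. There are $O(n_1n_2/B^2)$ pairs of bands. The space for these tables does not depend on $p$, because all chunks are summed into the same tables.

**Query.** Find the two bands and the local row indices $i,j$, and let $w=w(i,j)$. By Lemma 6, the requested entry is

$$\sum_{|J|<t}P_J(w)+\sum_{|J|=t}Q_J(w).$$

By (3) there are at most $R$ terms. Each $P_J(w)$ is computed in $O(p)$ time from the stored values of $\phi_J$ and $\psi_J$. Each $Q_J(w)$ is one lookup.

**Addressing and word size.** The pattern of table accesses does not depend on the matrices. We precompute once the relative addresses used by the recurrence, and the at most $R$ relative addresses needed by each local pair $(i,j)$. This takes $O(B^3)$ time and space, and makes every access above take constant time. All stored integers are polynomially bounded, because $2^\ell\le B\le n_1$. ∎

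## 3. Fast queries

**Proof of Theorem 2.** Use the parameters of Section 2. The hypothesis gives

$$B^2\sqrt D\le2^{6tb^3+bt/2}\le N. \tag{5}$$

Let $H=\lceil D^{1/4}\rceil$, and let $f_e$ be the number of sets containing the element $e$. Call $e$ *heavy* if $f_e>N/H$, and *light* otherwise. There are fewer than $H$ heavy elements.

For each pair of sets with a common light element, store the list of their common light elements, and its length, in a dictionary. The lists have total length

$$\sum_{e\text{ light}}f_e^2\le N^2/H,$$

and they can be generated in $O(N^2/H)$ time.

Build a balanced binary tree whose leaves are the heavy elements. For each node, form the incidence matrix between the sets and the heavy elements below that node, padded to $N$ rows. Apply Theorem 4 with $X$ and $Y$ both equal to this matrix. Here $p=1$, so by (5) each node costs $O(N^2/\sqrt D)$ time and space. There are fewer than $2H$ nodes, so the total is $O(N^2/D^{1/4})$.

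To count $S_i\cap S_j$, add the length of its light list to the matrix entry at the root. To list it, output the light list and then traverse the tree, entering only nodes whose entry is nonzero. The tree has height $O(bt)$, so the delay is $O(btR)$. ∎

**Proof of Corollary 3.** For part 1, take $t=1$ and $b=\lfloor\sqrt T/2\rfloor$. Then $7b^3\le\log N$ and $R=O(T)$. If $b<64$, then $T$ is bounded and a table of all answers suffices.

For part 2, let $b\ge64$ be the least integer with $\log(11b^2)/(7b^3)\le\tau$. Then $b=\Theta((\log(1/\tau)/\tau)^{1/3})$. Take $t=\lfloor\log N/(7b^3)\rfloor$, which is positive for large $N$. Then $R\le N^\tau$ and the space is $O(N^{2-1/(28b^2)})$. ∎

## 4. Inverting a function with a small range

**Lemma 7.** *Let $g\ge2$ and $U\ge g^6$ be integers, and put $W=g^5$. Suppose we are given $N^{O(1)}$ functions*
$$F:[U]\to[W]\cup\{\bot\},$$
*each of which can be evaluated in constant time. In expected polynomial time we can build a shared structure of size $\tilde O(U+g^8)$, and advice of size $\tilde O(W/g)$ for each function, with the following property. Given one of the functions $F$ and a value $y\in[W]$, we find a preimage of $y$ under $F$, or report that none exists, in $\tilde O(U/g)$ time.*

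*Proof.* Let $\lambda=\Theta(\log N)$ be an integer with a sufficiently large implied constant. All random choices are shared by the functions and stored explicitly. We analyze one function $F$ and take a union bound at the end.

**Step 1: remove frequent values.** Sample $\lceil\lambda U/g\rceil$ independent uniform positions in $[U]$. Call a value *seen* if $F$ takes it at a sampled position. Call a position $x$ *hidden* if $F(x)\ne\bot$ and $F(x)$ is not seen.

A value with at least $g$ preimages is unseen with probability at most $e^{-\lambda}$. So we may assume that every unseen value has fewer than $g$ preimages. There are then at most $V:=gW=g^6$ hidden positions.

We do not store the seen values. A query evaluates $F$ on the sample and marks them in a temporary array, in $O(W+\lambda U/g)=\tilde O(U/g)$ time. If $y$ is seen, the query is finished.

**Step 2: shrink the domain.** Assign each position independently and uniformly to one of $V$ *slices*. A slice has $U/V\ge1$ positions in expectation, and at most one hidden position in expectation. By the Chernoff bound, it has at most $\lambda U/V$ positions and at most $\lambda$ hidden positions, except with probability $2\cdot2^{-\lambda}$. Assume this holds for all slices.

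Let $\Omega=[V]\times[\lambda]$. A point $(a,r)\in\Omega$ *names* the $r$-th hidden position in slice $a$, if there is one. Define $G:\Omega\to[W]$ by

$$G(a,r)=\begin{cases}F(x)&\text{if }(a,r)\text{ names }x,\\ 1+(a\bmod W)&\text{if }(a,r)\text{ names no position}.\end{cases}$$

Once the seen values are marked, $G$ can be evaluated in $\tilde O(U/g^6)$ time by scanning one slice.

Each value has at most $g+g\lambda\le2g\lambda$ preimages under $G$, and $|\Omega|=gW\lambda$. Hence

$$\Pr_{z\in\Omega}[G(z)=v]\le2/W\qquad\text{for every }v\in[W]. \tag{6}$$

For each unseen value $y\in[W]$ in the image of $F$, fix a *target* $z^*\in\Omega$ that names a preimage of $y$.

**Step 3: cover the targets by chains.** Put $L=g^2$ and $\nu=\lfloor W/(6L)\rfloor$. Since $g\ge2$, we have $\nu\ge1$, and hence $\nu\ge W/(12L)$.

A *table* uses independent uniformly random functions $\rho_1,\dots,\rho_{L-1}:[W]\to\Omega$ and $\nu$ independent uniform starting points in $\Omega$. A starting point $z_1$ generates the chain

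$$z_{r+1}=\rho_r(G(z_r)),\qquad 1\le r<L.$$

Its *end value* is $G(z_L)$. For each chain whose end value is unique in the table, the advice for $F$ stores the starting point in a dictionary keyed by the end value.

To search a table for $y$, do the following for each $r\in[L]$. Suppose that $G(z_r)=y$, and compute the resulting end value. If it is in the dictionary, replay the stored chain and check whether any of its points names a preimage of $y$. This takes $O(L^2)$ evaluations of $G$ in total. It succeeds whenever the target $z^*$ lies on a stored chain.

We claim that

$$\Pr[z^*\text{ lies on a stored chain}]\ge\frac1{24g\lambda}. \tag{7}$$

Fix a chain and a step $r$. The points of one chain are independent and uniform, since each step uses a fresh random function. So its $r$-th point is $z^*$ with probability $1/|\Omega|$. Given this, it visits $z^*$ at some other step with probability at most $L/|\Omega|\le3L/W$.

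Now condition on this entire chain, and expose a second chain step by step. Its first point is uniform. As long as the two chains have different $G$-values at the current step, its next point is also uniform. By (6), a uniform point equals $z^*$, or has the same $G$-value as the corresponding point of the first chain, with probability at most $3/W$. So, except with probability $3L/W$, the second chain avoids $z^*$ and has a different end value.

Take a union bound over the $\nu$ chains, and note that $3\nu L/W\le1/2$. With probability at least $1/(2|\Omega|)$, the target occurs at the chosen chain and step, it occurs nowhere else in the table, and that chain is stored. These events are disjoint for the $\nu L$ choices of chain and step. Their total probability is at least

$$\frac{\nu L}{2|\Omega|}\ge\frac{W/12}{2gW\lambda}=\frac1{24g\lambda},$$

which proves (7).

Use $24g\lambda^2$ independent tables. A given target is missed by all of them with probability at most $e^{-\lambda}$.

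**Resources.** The advice for one function has size $O(g\lambda^2\nu)=\tilde O(W/g)$. The sample and the slices occupy $\tilde O(U)$ shared words, and the random functions occupy $O(g\lambda^2LW)=\tilde O(g^8)$. A query makes $O(g\lambda^2L^2)=\tilde O(g^5)$ evaluations of $G$, which take $\tilde O(U/g)$ time in total.

Over all functions, values and slices there are $N^{O(1)}$ failure events, each of probability $2^{-\Omega(\lambda)}$. So with probability at least $1/2$ none occurs. Preprocessing checks all of them in polynomial time and starts again if one occurs. After that, every query is answered correctly. ∎

## 5. The whole tradeoff curve

Let $C=1.2\cdot10^6$.

**Proposition 8.** *Let $g\ge2$ and $n,s\ge g^C$ be integers. Any $n$ sets of size at most $s$ can be preprocessed in expected polynomial time into a structure of size*
$$\tilde O(n^2/g+ns\,g^C)$$
*that answers emptiness and witness queries in $\tilde O(s/g)$ time.*

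*Proof.* Store each set as an array and as a dictionary. Put $W=g^5$. Call an element *popular* if it lies in more than $n/W$ sets. A query searches separately for a popular witness and an unpopular witness.

**Popular elements.** There are at most $u:=sW$ popular elements. Label them by distinct integers in $[u]$.

We use Theorem 4 with $b=64$ and $t=\lceil(\log g)/8\rceil$. Then

$$g^8\le D\le2^{64}g^8\le g^{72},\qquad B^2=D^{16512}\le g^C.$$

In particular, $n\ge B$ and $u\ge D$. For two $n\times u$ matrices we have $p=O(sW/D)=O(s)$, so the space is $O(n^2/g^4+ns\,g^C)$. By (2), the query time is

$$O(pR)=O(sW/D^{3/4})=O(s/g).$$

We obtain witnesses by the standard isolation argument. For each $a=1,\dots,\lceil\log u\rceil+1$, choose $O(\log N)$ random subsets of $[u]$, including each label independently with probability $2^{-a}$. For each subset, store the matrix product whose $(i,j)$ entry is the sum of the chosen labels of the popular elements in $S_i\cap S_j$.

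Suppose a pair of sets shares $k\ge1$ popular elements, and take $a$ with $2k\le2^a<4k$. A subset at this rate contains exactly one of their labels with probability at least

$$k2^{-a}(1-k2^{-a})\ge1/8.$$

So with high probability every such pair has a witness isolated by some subset. Preprocessing verifies this and repeats if necessary.

A query computes its $O(\log^2N)$ matrix entries and tests whether any of them is the label of a common element. This finds a popular witness whenever one exists.

**Unpopular elements.** Permute the sets at random and cut them into $\lceil n/W\rceil$ groups of size at most $W$. A given unpopular element lies in at least $\mu$ sets of a given group with probability at most

$$\binom W\mu W^{-\mu}\le1/\mu!.$$

Thus, for some $\mu=O(\log N)$, we may assume that each unpopular element lies in at most $\mu$ sets of each group. Again we verify this and repeat if necessary.

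Store a dictionary that maps a pair (group, unpopular element) to the array of members of the group containing that element, omitting empty arrays. It has size $O(ns)$.

For each set $S_i$ and each group $\Gamma$, define

$$F_{i,\Gamma}:[s]\times[\mu]\to[W]\cup\{\bot\}$$

as follows. On input $(a,r)$, take the $a$-th element $e$ of $S_i$, and return the index within $\Gamma$ of the $r$-th member of $\Gamma$ that contains $e$. Return $\bot$ if $e$ does not exist, is popular, or lies in fewer than $r$ members of $\Gamma$. This takes constant time.

A set $S_j\in\Gamma$ shares an unpopular element with $S_i$ exactly when its index has a preimage under $F_{i,\Gamma}$. Any preimage gives a witness.

Apply Lemma 7 to all these functions, with $U=s\mu\ge g^6$. The query time is $\tilde O(s/g)$, and the shared space is $\tilde O(s+g^8)$. The advice has total size

$$n\,\lceil n/W\rceil\cdot\tilde O(W/g)=\tilde O(n^2/g).\qquad∎$$

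**Proof of Theorem 1.** We may assume that $N$ is large in terms of $\tau$. Set

$$\gamma=\frac{\min\{\tau,1-2\tau\}}{C+2},\quad g=\lfloor N^\gamma\rfloor,\quad T=\lceil N^\tau\rceil,\quad s=\lceil T\sqrt g\rceil,\quad n'=\lceil N/T\rceil.$$

Call a set *small* if its size is at most $T$, *large* if its size exceeds $s$, and *medium* otherwise. At most $n'$ sets are not small, and at most $n'/\sqrt g$ are large. Store every set as an array and as a dictionary, in $O(N)$ total space. There are three cases.

* **One query set is small.** Scan it and test each element for membership in the other set. This takes $O(T)$ time.

* **Neither set is small, and one is large.** Store the answer and a witness for every such pair. This takes $O(n'^2/\sqrt g)$ space.

* **Both sets are medium.** Apply Proposition 8 to the medium sets, padded with empty sets to a total of $n'$. Its hypotheses hold because $g^C\le N^\tau\le\min\{s,n'\}$. The query time is $\tilde O(s/g)=\tilde O(T/\sqrt g)=O(T)$. Since $g^{C+2}\le N^{1-2\tau}$, the space is
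$$\tilde O\big(n'^2/g+Ng^{C+1/2}\big)=\tilde O(N^{2-2\tau}/g).$$

The total space is $O(N^{2-2\tau}/\sqrt g)=O(N^{2-2\tau-\gamma/2})$, and $\gamma/2\ge\varepsilon$. ∎

## 6. What remains open

**Linear space.** Is query time $N^{1/2-\varepsilon}$ possible with $O(N)$ space? In our construction, the only polynomial overhead over the input size comes from the tables $\phi_J$ and $\psi_J$ for popular elements.

**Constant query time.** Corollary 3 saves more than every polylogarithmic factor at query time $O((\log\log N)^3)$, but it does not refute the constant-time conjecture of [CP10, PR14]. We also do not know whether space $N^{2-\varepsilon}$ is compatible with query time $N^{o(1)}$.
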